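\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\bproof}{\noindent{\it Proof: }}
\newcommand{\eproof}{\hfill$\square$\medskip}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Cs}{{C$^*$-algebra}}
\newcommand{\Afr}{{\mathfrak A}}
\newcommand{\Tr}{{\mathrm{Tr}}}
\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\Cred}{C^*_{\mathrm{red}}}

\begin{document}

\title{Central sequences in free product C$^*$--algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ideal structure and the traces of the norm central sequence
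algebra $F(A)$, when $A$ is a tracial reduced free product of separable nuclear
C$^*$--algebras satisfying Avitzour's condition. This includes the reduced
C$^*$--algebras of the free groups. The algebra $F(A)$ is the unitization of a
purely infinite, stably projectionless C$^*$--algebra, in which comparison of
positive elements is decided by their ranks. The ideals of $F(A)$ are totally
ordered, and its only tracial state is a character. The main step, proved with
random matrices, is that all compressions of $A$ by elements of small rank
approximately factor through a single matrix algebra.
\end{abstract}

\section*{Introduction}

Consider a countable family of unital C$^*$--algebras $A_\iota$, $\iota\in I$,
with faithful tracial states $\tau_\iota$, and their reduced free product
(see \cite{Avi}, \cite{VDN})
\begin{equation}\label{eq-rfp}
(A,\tau)=\mathop{*}_{\iota\in I}\,(A_\iota,\tau_\iota).
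\end{equation}
The basic example is the reduced C$^*$--algebra of a free group.

Dykema and R\o rdam \cite{DR1}, \cite{DR2} discovered that the trace governs
comparison in $A$. When infinitely many factors contain a unitary of trace
zero, they showed that it determines the order on $K_0(A)$ and decides whether
$A$ has real rank zero. Robert's theory of selfless C$^*$--algebras \cite{Rob}
grew out of this, and strict comparison is now also known for finite free
products \cite{AGKP}, \cite{Oz}, \cite{FKOP}. For nuclear factors satisfying
the UCT there is even a classification theorem \cite{ELN}. The last example
in~\cite{DR2} shows, however, that this regularity does not come from
approximately central matrix algebras. One is left with the question of what the
approximately central elements of a free product look like.

These elements form the central sequence algebra $F(A)=A_\omega\cap A'$.
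For nuclear $A$, the passage from comparison in $A$ to comparison in $F(A)$ is
the heart of the absorption theorems of Kirchberg \cite{KP} and of Matui and
Sato \cite{MS}. Much less is known for free products. If the von Neumann algebra
generated by $A$ is a full factor, then the trace gives a character on $F(A)$.
Kirchberg \cite{Kir} asked whether $F(\Cred(\mathbb F_2))$ is commutative, and
Ando and Kirchberg \cite{AK} showed that it is not even of type~I. To our
knowledge, its characters, traces and ideals have not been determined.

In this paper we determine them, for every free product~(\ref{eq-rfp}) of
separable nuclear C$^*$--algebras that satisfies Avitzour's condition. Let $J$ be
the kernel of the character just mentioned. We show that comparison of positive
elements of $J$, inside $F(A)$, is decided by the ranks of their representing
sequences. It follows that $J$ is purely infinite, although $F(A)$ is stably
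finite and has no nontrivial projections. It also follows that $F(A)$ has only
one tracial state, that its ideals form a chain, and that $J$ has no simple
subquotient. Thus $J$ is a naturally occurring relative of R\o rdam's purely
infinite AH--algebra~\cite{RorAH}.

The reason is that $A$ behaves like a nuclear C$^*$--algebra on corners of small
trace. This rests on an estimate (Lemma~\ref{lem-small}) for the quadratic forms
$\sum_j\langle a_j\xi x_j,\xi\rangle$ on vectors $\xi$ of small support. It
resembles the theorem of Akemann and Ostrand \cite{AO}, but the coefficients
$x_j$ range over the whole von Neumann algebra and may depend on~$\xi$. Its proof
borrows from Hayes \cite{Hayes} the combination of strong convergence,
concentration of measure and exactness, and it uses a counting argument of the
kind found in Pisier's work on quantum expanders~\cite{Pis}.

We do not treat nontracial states or nonnuclear factors, and we do not determine
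$F(A)$ up to isomorphism. Nor do our results settle whether every simple reduced
group C$^*$--algebra has strict comparison.

\section{Comparison between central sequences}

In this section $A$ is a separable, unital, simple, infinite dimensional \Cs{}
with a tracial state $\tau$. We isolate three properties of $(A,\tau)$ that
together determine comparison in the kernel of the trace on $F(A)$.

We write $a\lesssim b$ for Cuntz subequivalence. For $a\in M_n(A)^+$ we let
$D_\tau(a)=\lim_k(\tau\otimes\Tr_n)(a^{1/k})$, with $\Tr_n$ unnormalized.
As in \cite{DR2}, $f_t$ is the continuous function that is $0$ on $[0,t/2]$, is
$1$ on $[t,\infty)$ and is linear in between. We use two facts from
\cite[Section~2]{RorUHF}. If $\|a-b\|<\ep$, then $(a-\ep)_+\lesssim b$. If
$a\lesssim b$ and $\ep>0$, then $(a-\ep)_+=x(b-t)_+x^*$ for some $x$ and some
$t>0$. A \Cs{} is purely infinite if and only if $a\oplus a\lesssim a$ for all
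its positive elements $a$. In that case its matrix algebras are purely infinite,
and $a\lesssim b$ whenever $a$ lies in the ideal generated by $b$;
see~\cite{KR1}. Ideals are always closed and two--sided.

Fix a free ultrafilter $\omega$ on $\N$; limits in $n$ and the words ``almost
all $n$'' refer to~$\omega$. Let $A_\omega$ be the norm ultrapower, and put
\[
F(A)=A_\omega\cap A',\qquad
J=\{(x_n)\in F(A)\mid \lim\tau(x_n^*x_n)=0\}.
\]
Positive contractions will always be represented by sequences of positive
contractions. For positive $a=(a_n)$ and $b=(b_n)$ in $A_\omega$, write
$a\le_\tau b$ if for every $\ep>0$ there is $t>0$ such that
\[
D_\tau((a_n-\ep)_+)\le D_\tau((b_n-t)_+)\quad\text{for almost all }n.
\]
By the two facts above, this does not depend on the representing sequences, and
it holds whenever $a\lesssim b$ in $A_\omega$.

The three properties are as follows.
\begin{itemize}
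\item[($\alpha$)] If $a,b\in M_n(A)^+$ and $D_\tau(a)<D_\tau(b)$, then
$a\lesssim b$.
\item[($\beta$)] There are unitaries $u_1,\dots,u_k\in A$ and $C>0$ such that
$\|x-\tau(x)1\|_2\le C\max_j\|[x,u_j]\|_2$ for all $x\in A$.
\item[($\gamma$)] For every finite set $S\subseteq A$ and every $\ep>0$ there
are $\delta>0$ and a unital completely positive (u.c.p.) map
$\sigma\colon A\to M_d(\C)$ with the following property. For each positive
contraction $e\in A$ with $D_\tau(e)\le\delta$ there is a completely positive
map $\rho\colon M_d(\C)\to A$ such that
\[
\|\rho(\sigma(x))-exe\|<\ep,\qquad x\in S.
\]
\end{itemize}
It is essential in ($\gamma$) that $d$ does not depend on $e$.

\begin{lemma}\label{lem-gap}
Assume {\rm($\beta$)}. Let $a=(a_n)\in J$ be a positive contraction, let
$0<s<t$ and let $m\in\N$. Then
$m\,D_\tau((a_n-t)_+)\le D_\tau((a_n-s)_+)$ for almost all $n$.
\end{lemma}

\bproof
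Put $c_n=(a_n-s)_+$ and $r_n=D_\tau(c_n)$. Then $\tau(c_n)\le r_n$, and
$r_n\le\tau(a_n)/s\to0$. The support of $c_n-u_jc_nu_j^*$ has trace at most
$2r_n$, so $\|[c_n,u_j]\|_2^2\le2r_n\|[c_n,u_j]\|^2$. Hence
\[
(t-s)^2D_\tau((a_n-t)_+)\le\|c_n\|_2^2
\le r_n\bigl(r_n+2C^2\max_j\|[c_n,u_j]\|^2\bigr),
\]
and the expression in parentheses tends to $0$.
\eproof

The next proof follows the excision argument of Matui and Sato \cite{MS} (see
also~\cite{KR2}), with ($\gamma$) taking the place of nuclearity.

\begin{lemma}\label{lem-comp}
Assume {\rm($\alpha$)} and {\rm($\gamma$)}. Let $e=(e_n)$ and $b=(b_n)$ be
positive contractions in $F(A)$ and let $t>0$. Suppose that for every $m\in\N$,
\begin{equation}\label{eq-small}
m\,D_\tau(e_n)\le D_\tau((b_n-t)_+)\quad\text{for almost all }n.
\end{equation}
Then $e\lesssim b$ in $F(A)$.
\end{lemma}

\bproof
It is enough to find $s\in A_\omega$ such that
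\begin{equation}\label{eq-s}
f_{t/2}(b)s=s,\qquad s^*xs=exe=e^2x\quad(x\in A).
\end{equation}
Indeed, (\ref{eq-s}) gives $(xs-sx)^*(xs-sx)=0$ for $x\in A$, so that
$s\in F(A)$ and $e\lesssim e^2=s^*f_{t/2}(b)s\lesssim b$. By the usual
reindexing argument \cite[Lemma~3.1]{KR2}, it suffices, given a finite set
$S\subseteq A$ containing $1$ and given $0<\eta<1$, to satisfy the first
equation exactly and the second within $4\eta$ for $x\in S$.

Take $\sigma\colon A\to M_d(\C)$ from ($\gamma$) for $(S,\eta)$. We have
$D_\tau(e_n)\to0$ by~(\ref{eq-small}). Apply ($\gamma$) to $e_n^{1/2}$ and
multiply the resulting map on both sides by $e_n^{1/2}$. For almost all $n$ this
gives a completely positive map $\rho_n\colon M_d(\C)\to\overline{e_nAe_n}$ with
\[
\|\rho_n(\sigma(x))-e_nxe_n\|<\eta,\qquad x\in S.
\]
In particular $\|\rho_n\|\le2$. The Choi matrix
$c_n=[\rho_n(e_{ij})]\in M_d(A)^+$ satisfies $D_\tau(c_n)\le d\,D_\tau(e_n)$.

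Fix a pure state $\lambda$ on $A$. Its GNS representation is faithful and
contains no nonzero compact operator. By Glimm's lemma for matrix valued maps
(see \cite[Section~1.7]{BO}), there are $z_1,\dots,z_d\in A$ such that
\[
\bigl\|\sigma(x)-[\lambda(z_i^*xz_j)]_{i,j}\bigr\|<\eta,\qquad x\in S.
\]
There is a nonzero $w\in A^+$ such that
\begin{equation}\label{eq-exc}
\bigl\|y^*\bigl(z_i^*xz_j-\lambda(z_i^*xz_j)\bigr)y'\bigr\|
\le\frac{\eta}{2d^2}\,\|y\|\,\|y'\|
\end{equation}
for all $x\in S$, all $i,j$ and all $y,y'\in\overline{wA_\omega}$. To get it,
take a positive element $w_1$ of norm one that excises $\lambda$ well enough on
the elements $z_i^*xz_j$ (see \cite{AAP}), and put $w=(w_1-1+\theta)_+$ with
$\theta>0$ small. Then $\|w_1y-y\|\le\theta\|y\|$ for
$y\in\overline{wA_\omega}$, which gives~(\ref{eq-exc}).

Let $g=w^2f_t(b)$. This is a positive element of $A_\omega$, represented by a
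positive sequence $(g_n)$. By simplicity there are $v_1,\dots,v_K\in A$ with
$\sum v_k^*w^2v_k=1$, and then $\sum v_k^*gv_k=f_t(b)$. Choose $\kappa>0$ with
$\kappa\sum\|v_k\|^2<1/2$. For almost all $n$ we have
$\|f_t(b_n)-\sum v_k^*(g_n-\kappa)_+v_k\|<1/2$, and therefore
\[
D_\tau((b_n-t)_+)\le D_\tau\bigl((f_t(b_n)-\tfrac12)_+\bigr)
\le K\,D_\tau((g_n-\kappa)_+).
\]
Taking $m=2dK$ in~(\ref{eq-small}) gives
$2D_\tau(c_n)\le D_\tau((g_n-\kappa)_+)$. So $c_n\lesssim(g_n-\kappa)_+$ for
almost all $n$, either by ($\alpha$) or because $c_n=0$. Thus there are
$y_{1,n},\dots,y_{d,n}\in(g_n-\kappa)_+^{1/2}A$ with
$\|y_{i,n}^*y_{j,n}-\rho_n(e_{ij})\|\le1/n$.

The elements $y_i=(y_{i,n})_n$ of $A_\omega$ satisfy $\|y_i\|^2\le2$ and
$f_\kappa(g)y_i=y_i$. Hence $y_i\in\overline{wA_\omega}$ and
$f_{t/2}(b)y_i=y_i$. Put $s=\sum_iz_iy_i$. Since $b$ commutes with the $z_i$, we
have $f_{t/2}(b)s=s$. For $x\in S$, by~(\ref{eq-exc}), $s^*xs$ is within $\eta$
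of $\sum_{i,j}\lambda(z_i^*xz_j)y_i^*y_j$. This is within $2\eta$ of
$(\rho_n(\sigma(x)))_n$, which is within $\eta$ of $exe$.
\eproof

\begin{theorem}\label{thm1}
Let $A$ be a separable, unital, simple, infinite dimensional \Cs{} with a
tracial state $\tau$ satisfying {\rm($\alpha$)}, {\rm($\beta$)} and
{\rm($\gamma$)}. Then $J\ne0$, $F(A)=\C1+J$, and:
\begin{itemize}
\item[{\rm(i)}] for $a,b\in J^+$ we have $a\lesssim b$ in $F(A)$ if and only if
$a\le_\tau b$; moreover, one of $a\lesssim b$ and $b\lesssim a$ always holds;
\item[{\rm(ii)}] $J$ is purely infinite and stably projectionless, the only
projections in $F(A)$ are $0$ and $1$, and the only tracial state on $F(A)$ is
the character with kernel $J$;
\item[{\rm(iii)}] the ideals of $F(A)$ are totally ordered by inclusion, $J$ is
the largest proper one, and strictly between any two distinct ideals of $J$
there is a third.
\end{itemize}
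\end{theorem}

\bproof
By ($\beta$), $x-\lim\tau(x_n)1\in J$ for each $x=(x_n)\in F(A)$. Since $A$ is
infinite dimensional, it contains positive elements $e_n$ of norm one with
$\tau(e_n)\to0$. The trace--kernel ideal of $A_\omega$ is a $\sigma$--ideal
\cite[Section~4]{KR2}, so some element of $J$ acts as a unit on $(e_n)$. Thus
$J\ne0$.

(i). We may assume that $a$ and $b$ are contractions. We have already noted that
$a\lesssim b$ implies $a\le_\tau b$. Suppose that $a\le_\tau b$ and let $\ep>0$.
Choose $t>0$ with $D_\tau((a_n-\ep/2)_+)\le D_\tau((b_n-t)_+)$ for almost
all~$n$. By Lemma~\ref{lem-gap}, $e_n=(a_n-\ep)_+$ satisfies~(\ref{eq-small}).
So $(a-\ep)_+\lesssim b$ by Lemma~\ref{lem-comp}, and hence $a\lesssim b$.

If $a\le_\tau b$ fails, then, because $\omega$ is an ultrafilter, there is
$\ep>0$ such that for every $t>0$ we have
$D_\tau((b_n-t)_+)<D_\tau((a_n-\ep)_+)$ for almost all $n$. Thus $b\le_\tau a$.

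(ii). For $\ep>0$ let $h_\ep(t)=\min(t,(\ep-t)_+)$. We claim that every positive
contraction $a\in J$ satisfies
\begin{equation}\label{eq-bottom}
a\lesssim h_\ep(a).
\end{equation}
Indeed, if $0<t\le\ep/2$, then Lemma~\ref{lem-gap} gives, for almost all $n$,
\[
D_\tau((a_n-t)_+)\le D_\tau((a_n-t/2)_+)-D_\tau((a_n-t)_+)
\le D_\tau\bigl((h_\ep(a_n)-t/2)_+\bigr).
\]
So $a\le_\tau h_\ep(a)$, and (i) applies. Since $(a-\ep)_+$ and $h_\ep(a)$ are
orthogonal,
\[
(a-\ep)_+\oplus a\lesssim(a-\ep)_++h_\ep(a)\le a.
\]
As $\ep$ is arbitrary, $a\oplus a\lesssim a$. Thus $J$ is purely infinite.

A nonzero projection in $M_n(J)$ would be infinite, which is impossible because
$A$, and hence $A_\omega$, is stably finite. If $p\in F(A)$ is a projection,
then $p$ or $1-p$ lies in $J$, so $p\in\{0,1\}$. Finally, the relation
$a\oplus a\lesssim a$ forces every tracial state to vanish on $J$.

(iii). The last assertion of (i) shows that the ideals of $J$ are totally
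ordered. Let $L$ be an ideal of $F(A)$ that is not contained in $J$. Then
$L+J=F(A)$, so $1-a\in L$ for some positive contraction $a\in J$. Since
$h_1(a)\le1-a$, (\ref{eq-bottom}) gives $a\in L$, and so $L=F(A)$.

Now let $L_1\subsetneq L_2$ be ideals of $J$. Choose a positive contraction
$a\in L_2$ and $\ep>0$ with $(a-\ep)_+\notin L_1$. The ideal $L$ generated by
$(a-\ep)_+$ satisfies $L_1\subsetneq L\subseteq L_2$. If $a$ belonged to $L$,
then $a\lesssim(a-\ep)_+$, and so
$D_\tau((a_n-\ep/2)_+)\le D_\tau((a_n-\ep)_+)$ for almost all $n$. By
Lemma~\ref{lem-gap} this would force $(a-\ep)_+=0$. Hence $L\ne L_2$.
\eproof

\section{Application to free products of nuclear C$^*$--algebras}

From now on $(A,\tau)$ is the reduced free product~(\ref{eq-rfp}), where $I$ is
countable, each $A_\iota$ is separable, unital and nuclear, and each
$\tau_\iota$ is a faithful tracial state. We assume \emph{Avitzour's condition}:
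$I$ can be split into two parts, whose factors generate subalgebras $B_1$ and
$B_2$, so that there are unitaries $u\in B_1$ and $v,w\in B_2$ with
\[
\tau(u)=\tau(v)=\tau(w)=\tau(v^*w)=0.
\]
This holds as soon as three of the factors contain unitaries of trace zero, and
in particular under the hypothesis of~\cite{DR2}.

The algebra $A$ is infinite dimensional and simple, and $\tau$ is its only
tracial state~\cite{Avi}. So the von Neumann algebra $M$ generated by $A$ on
$L^2(A,\tau)$ is a II$_1$--factor. Moreover, $A$ is exact \cite{DykEx}. It is
selfless by \cite{FKOP} (see \cite{Rob} for infinite free products and
\cite{AGKP}, \cite{Oz} for groups), and hence satisfies ($\alpha$) by
\cite[Theorem~3.1]{Rob}.

Let $\Afr$ be the $*$--algebra generated by the $A_\iota$. It is spanned by $1$
and the \emph{reduced words} $b_1\cdots b_n$, where
$b_j\in\ker\tau_{\iota_j}$ and $\iota_j\ne\iota_{j+1}$. By \cite{BD}, any family
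of trace preserving u.c.p.\ maps $\Phi_\iota$ on the factors has a free product.
This is a trace preserving u.c.p.\ map between the reduced free products, and it
sends $b_1\cdots b_n$ to $\Phi_{\iota_1}(b_1)\cdots\Phi_{\iota_n}(b_n)$.

By an \emph{orthonormal system} we mean a finite sequence $S=(a_0,\dots,a_l)$ of
self--adjoint elements of $\Afr$, orthonormal in $L^2(A,\tau)$, with $a_0=1$.
For a tuple $x=(x_0,\dots,x_l)$ in a \Cs{} $B$, put
\[
\|x\|_S=\Bigl\|\sum_{j=0}^la_j\otimes x_j^\op\Bigr\|_{A\otimes_{\min}B^\op},
\qquad c_S=\sum_{j=0}^l\|a_j\|^2.
\]
Slicing with $\tau(a_j\,\cdot\,)$ shows that $\|x_j\|\le\|x\|_S$. Note also that
$\sum\|a_j\|\le c_S$.

\begin{theorem}\label{thm-main}
Let $(A,\tau)$ be the reduced free product of countably many separable, unital,
nuclear C$^*$--algebras with respect to faithful tracial states, and assume
Avitzour's condition. Then $(A,\tau)$ has property {\rm($\gamma$)}, and $F(A)$
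is the unitization of the nonzero ideal $J$. Furthermore,
\begin{itemize}
\item[{\rm(i)}] any two elements $a,b\in J^+$ are comparable in $F(A)$, and
$a\lesssim b$ if and only if $a\le_\tau b$;
\item[{\rm(ii)}] $J$ is purely infinite and stably projectionless, and $F(A)$
has no nontrivial projections and exactly one tracial state, which is a
character;
\item[{\rm(iii)}] the ideals of $F(A)$ are totally ordered, and $J$ has no
nonzero simple subquotient.
\end{itemize}
\end{theorem}

\bproof
By Theorem~\ref{thm1} we need only verify ($\beta$) and ($\gamma$).

Property ($\beta$) is the argument of Murray and von Neumann, as
in~\cite{Bar}. Regard $A$ as the free product of $B_1$ and $B_2$, and let
$H_i\subseteq L^2(A,\tau)$ be the closed span of the reduced words beginning in
$B_i$. Then $uH_2u^*\subseteq H_1$, while $vH_1v^*\subseteq vH_1$ and
$wH_1w^*\subseteq wH_1$ are orthogonal subspaces of $H_2$. Let $x\in A$, let
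$r_i$ be the norm of its component in $H_i$, and let $\theta$ be the largest of
the $2$--norms of $[x,u]$, $[x,v]$ and $[x,w]$. We get $r_2\le r_1+\theta$ and
$\sqrt2(r_1-\theta)\le r_2$. Hence $r_1\le6\theta$ and $r_2\le7\theta$, so that
$\|x-\tau(x)1\|_2\le10\,\theta$.

We prove ($\gamma$) using Lemmas~\ref{lem-Theta} and~\ref{lem-small} below. By
density and linearity it suffices to treat an orthonormal system
$S=(a_0,\dots,a_l)$. Let $\ep>0$, write $c=c_S$, and choose $0<\theta<1$ with
$3\theta c<\ep$. Since $A\subseteq B(H)$ is exact, there are u.c.p.\ maps
$\sigma\colon A\to M_d(\C)$ and $\sigma'\colon M_d(\C)\to B(H)$ with
$\|\sigma'(\sigma(a_j))-a_j\|\le\theta$ for all $j$. After adding one
dimensional direct summands to $\sigma$, we may assume that $\tau$ and the
states
\begin{equation}\label{eq-states}
\tau\bigl((1\pm a_j/\|a_j\|)\,\cdot\,\bigr),\qquad 1\le j\le l,
\end{equation}
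occur among the diagonal entries of $\sigma$. Take $\delta$ from
Lemma~\ref{lem-small} for $S$ and $\theta$, and let $e\in A$ be a positive
contraction with $D_\tau(e)\le\delta$.

Consider the convex cone
\[
\mathcal C=\bigl\{(\rho(\sigma(a_j)))_{j=0}^l \bigm|
\rho\colon M_d(\C)\to M\text{ completely positive}\bigr\}.
\]
It is weak$^*$ closed by the Krein--\v Smulian theorem, since
$\|\rho\|=\|\rho(\sigma(a_0))\|$. We claim that it contains
\begin{equation}\label{eq-tuple}
(e^2+3\theta c\,1,\ ea_1e,\ \dots,\ ea_le).
\end{equation}
Otherwise there are self--adjoint $h_0,\dots,h_l\in L^1(M,\tau)$ defining a
functional that is nonnegative on $\mathcal C$ and satisfies
\begin{equation}\label{eq-sep}
\sum_{j=0}^l\tau(h_j\,ea_je)+3\theta c\,\tau(h_0)<0.
\end{equation}
Every positive element of $M_d(M)$ is the Choi matrix of some $\rho$. So
nonnegativity on $\mathcal C$ means that $\sum_j\sigma(a_j)^t\otimes h_j\ge0$,
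where $t$ denotes the transpose. The diagonal entries given by $\tau$
and~(\ref{eq-states}) show that $h_0\ge0$ and $\pm h_j\le\|a_j\|h_0$. Adding a
small positive scalar to $h_0$, we may assume that $h_0$ has a bounded inverse.

Put $x_j=h_0^{-1/2}h_jh_0^{-1/2}$. These are self--adjoint elements of $M$ with
$\|x_j\|\le\|a_j\|$, and $\sum_j\sigma(a_j)\otimes x_j^\op\ge0$. Applying
$\sigma'\otimes\mathrm{id}$, we see that $y=\sum_ja_j\otimes x_j^\op$ satisfies
$-\theta c\le y\le c$. Thus $\|c-y\|\le(1+\theta)c$. The vector
$\xi=eh_0^{1/2}\in L^2(M,\tau)$ has support of trace at most $\delta$. So
Lemma~\ref{lem-small}, applied to the coefficients of $c-y$, gives
\[
c\|\xi\|_2^2-\sum_j\langle a_j\xi x_j,\xi\rangle\le(1+\theta)^2c\,\|\xi\|_2^2.
\]
Now $\langle a_j\xi x_j,\xi\rangle=\tau(h_j\,ea_je)$ and
$\|\xi\|_2^2\le\tau(h_0)$. Hence
$\sum_j\tau(h_j\,ea_je)\ge-3\theta c\,\tau(h_0)$, which
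contradicts~(\ref{eq-sep}) and proves the claim.

The entries of~(\ref{eq-tuple}) lie in $A$. Composing with the map $\Theta$ of
Lemma~\ref{lem-Theta}, we can therefore write~(\ref{eq-tuple}) as
$(\rho(\sigma(a_j)))_j$ with $\rho\colon M_d(\C)\to A^{**}$ completely positive.
Approximate the Choi matrix of $\rho$ in the weak$^*$ topology by positive
elements of $M_d(A)$. This shows that (\ref{eq-tuple}) lies in the weak closure,
and so in the norm closure, of the convex set of tuples coming from completely
positive maps $M_d(\C)\to A$. Since $3\theta c<\ep$, property ($\gamma$) follows.
\eproof

It remains to prove the two lemmas just used. Nuclearity of the factors enters
through the following approximations.

\begin{lemma}\label{lem-approx}
Let $B$ be a separable, unital, nuclear \Cs{} with a faithful tracial
state~$\tau$.
\begin{itemize}
\item[{\rm(i)}] There are trace preserving u.c.p.\ maps
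$\sigma_k\colon B\to(M_k(\C),\tr_k)$, $k\in\N$, such that
$\|\sigma_k(xy)-\sigma_k(x)\sigma_k(y)\|_2\to0$ for all $x,y\in B$.
\item[{\rm(ii)}] The identity map of $B$ is a point--norm limit of trace
preserving u.c.p.\ maps $B\to B$ of finite rank.
\end{itemize}
\end{lemma}

\bproof
If $\Psi\colon B\to(B',\tau')$ is u.c.p.\ and $\tau'\circ\Psi\le(1+\ep)\tau$,
then
\begin{equation}\label{eq-correct}
x\mapsto\frac{\Psi(x)}{1+\ep}+\Bigl(\tau(x)-\frac{\tau'(\Psi(x))}{1+\ep}\Bigr)1
\end{equation}
is a trace preserving u.c.p.\ map within $2\ep$ of $\Psi$. Let $z\in B^{**}$ be
the central support of $\tau$. The algebra $zB^{**}$ is hyperfinite \cite{Con}.
So the trace preserving conditional expectations $E\colon zB^{**}\to D$ onto
suitable finite dimensional subalgebras $D$ approximate the identity pointwise in
$\|\cdot\|_2$. We write $E(x)$ for $E(zx)$ when $x\in B$.

(i). Given $D$ and $\ep>0$, for all large $k$ there is a unital
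$*$--homomorphism $\pi\colon D\to M_k(\C)$ with
$\tr_k\circ\pi\le(1+\ep)\tau$. Apply~(\ref{eq-correct}) to $\pi\circ E$, and
let $D$ and $\ep$ vary slowly with $k$.

(ii). The maps in question form a convex set, so it suffices to approximate the
identity in the point--weak topology. Fix a finite subset of $B$ and $\ep>0$.
By Kaplansky's theorem, the inclusion $D\to zB^{**}$ is a pointwise
$\|\cdot\|_2$--limit of u.c.p.\ maps $\beta\colon D\to B$. Since $D$ is finite
dimensional, we can choose $E$ and $\beta$ so that $\Psi_1=\beta\circ E$
satisfies $\tau\circ\Psi_1\le(1+\ep)\tau$ and $\|\Psi_1(x)-x\|_2<\ep$ on the
finite set.

By nuclearity there is a u.c.p.\ map $\Psi_2\colon B\to B$, factoring through a
matrix algebra, with $\|\Psi_2(x)-x\|<\ep$ on the finite set. By Glimm's lemma,
the first map in the factorization can be taken to be the compression to a
finite dimensional subspace of $L^2(B,\tau)\otimes\ell^2$, spanned by finitely
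supported sequences with entries in $B$. Then there is a constant $C$ such that
$\Psi_2(x)\le C\tau(x)1$ for all $x\ge0$.

Let $h$ run through a net of positive contractions in $B$ that converges
strongly to $z$, and put
\[
\Psi_h(x)=h^{1/2}\Psi_1(x)h^{1/2}+(1-h)^{1/2}\Psi_2(x)(1-h)^{1/2}.
\]
These maps are u.c.p.\ and of finite rank, and eventually
\[
\tau\circ\Psi_h\le\bigl(1+\ep+C\tau(1-h)\bigr)\tau\le(1+2\ep)\tau.
\]
So (\ref{eq-correct}) makes them trace preserving at a cost of $4\ep$. They
converge in the point--weak$^*$ topology to $z\Psi_1+(1-z)\Psi_2$. This map in
turn tends to the identity as the finite set grows and $\ep\to0$.
\eproof

\begin{lemma}\label{lem-Theta}
There is a u.c.p.\ map $\Theta\colon M\to A^{**}$ with $\Theta(a)=a$ for all
$a\in A$.
\end{lemma}

\bproof
We use the construction of Ricard and Xu \cite{RX}. They proved that the
projection $P_n$ of $A$ onto the closed span of the reduced words of length
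$n\ge1$ has completely bounded norm at most $4n$. Put $P_0=\tau(\cdot)1$. For
$0<r<1$ the map $\sum_nr^nP_n$ is u.c.p., being the free product of the maps
$r\,\mathrm{id}+(1-r)\tau_\iota(\cdot)1$.

Let $\Phi$ be the free product of maps $\Phi_\iota$, where finitely many
$\Phi_\iota$ are as in Lemma~\ref{lem-approx}(ii) and the others equal
$\tau_\iota(\cdot)1$. The map $\sum_{n\le m}r^nP_n\Phi$ is unital, has finite
rank, is contractive for $\|\cdot\|_2$, and has completely bounded norm at most
$1+\sum_{n>m}4nr^n$. By Kaplansky's theorem it extends to a map $M\to A$ with
the same completely bounded norm. Choose a sequence of such maps that converges
pointwise to the identity on $A$ and whose completely bounded norms tend to~$1$.
Any point--weak$^*$ cluster point $\Theta$ is unital and completely contractive,
hence u.c.p.
\eproof

For the main estimate we need two facts about GUE matrices, normalized so that
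in size $N$ their density is proportional to $\exp(-N\Tr(X^2)/2)$.

The first is Gaussian concentration. If $f$ is a real function of finitely many
independent GUE matrices of size $N$, and $f$ is $L$--Lipschitz for the
unnormalized Hilbert--Schmidt norm, then $f$ exceeds its median by more than $t$
with probability at most $\exp(-Nt^2/2L^2)$.

The second is strong convergence with matrix coefficients, in the form given
in~\cite[Theorem~1.1]{CGH}; see \cite{BeC} and \cite{BoC} for earlier results.
Let $G$ be a tuple of a fixed number of independent GUE matrices of size $N$,
and let $s$ be a free semicircular tuple. Fix $q$, $C$ and $\ep>0$. Then, as
$N\to\infty$,
\begin{equation}\label{eq-strong}
\mathbb P\bigl(\|P(G)\|>(1+\ep)\|P(s)\|\bigr)\to0,
\end{equation}
uniformly over all noncommutative polynomials $P$ of degree at most $q$ whose
coefficients are matrices of size at most $CN$.

\begin{lemma}\label{lem-flat}
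Let $S=(a_0,\dots,a_l)$ be an orthonormal system, let $K\ge1$ and let $\ep>0$.
There is $\delta>0$ such that
\[
\Bigl|\sum_j\tau(\xi^*a_j\xi x_j)\Bigr|\le(1+\ep)\,\tau(p)
\]
whenever $p\in M$ is a projection with $\tau(p)\le\delta$, $x$ is a tuple in
$pMp$ with $\|x\|_S\le1$, and $\xi\in Mp$ satisfies $\|\xi\|\le K$ and
$\|\xi\|_2^2\le\tau(p)$.
\end{lemma}

\bproof
Choose $0<\theta<1$ with $(1+\theta)(1+2\theta)/(1-\theta)\le1+\ep$.

\emph{The model.}
Let $\chi=\exp(2\pi iH)$, where $H$ is the distribution function of the
semicircle law. Then $\chi$ is Lipschitz, and it takes a standard semicircular
element to a Haar unitary. Take maps $\sigma_{\iota,k}\colon A_\iota\to M_k(\C)$
from Lemma~\ref{lem-approx}(i). For $N=kN'$, let $X_\iota$, $\iota\in I$, be
independent GUE matrices in $M_N(\C)=M_k(\C)\otimes M_{N'}(\C)$, and put
$U_\iota=\chi(X_\iota)$. Define a unital linear map $\pi\colon\Afr\to M_N(\C)$ on
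reduced words by
\begin{equation}\label{eq-pi}
\pi(b_1\cdots b_n)=\prod_{j=1}^n
U_{\iota_j}\bigl(\sigma_{\iota_j,k}(b_j)\otimes1\bigr)U_{\iota_j}^*.
\end{equation}
A Lipschitz function acts on self--adjoint matrices as a Lipschitz map for the
Hilbert--Schmidt norm, with the same constant. So each $\pi(a_j)$ is a Lipschitz
function of finitely many $X_\iota$, with a constant that depends on neither $k$
nor $N$.

Fix $k$ for the moment. We can write
$X_\iota=k^{-1/2}\sum_\nu m_\nu\otimes G_{\iota,\nu}$, where $(m_\nu)$ is a
self--adjoint orthonormal basis of $(M_k(\C),\Tr_k)$ and the $G_{\iota,\nu}$ are
independent GUE matrices of size $N'$. If the $G_{\iota,\nu}$ are replaced by
free semicircular elements, the $X_\iota$ become semicircular elements that are
free from each other and from $M_k(\C)$; see \cite{VDN}. The $U_\iota$ then
become Haar unitaries $u_\iota$, and the algebras $u_\iota M_k(\C)u_\iota^*$ are
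free with respect to a faithful trace. Formula~(\ref{eq-pi}) becomes a free
product $\pi_\infty$ of trace preserving u.c.p.\ maps. Consequently $\pi_\infty$
preserves the trace, and
$\|\sum_j\pi_\infty(a_j)\otimes x_j^t\|\le\|x\|_S$ for every tuple $x$ of
matrices.

Approximate $\chi$ uniformly on $[-3,3]$ by polynomials, and recall that
$\|X_\iota\|\le3$ with probability tending to $1$. As $N'\to\infty$, asymptotic
freeness gives $\tr_N(\pi(a))\to\tau(a)$ in probability for each $a\in\Afr$, and
(\ref{eq-strong}) gives
\begin{equation}\label{eq-norm}
\mathbb P\Bigl(\Bigl\|\sum_j\pi(a_j)\otimes x_j^t\Bigr\|>1+\theta\Bigr)\to0,
\end{equation}
uniformly over $r\le N$ and over tuples $x$ in $M_r(\C)$ with $\|x\|_S\le1$.

\emph{A bound valid for all small coefficients at once.}
For a tuple $x$ in $M_r(\C)$ put
\[
Q_r(x)=\sup\Bigl\{\frac1r\Bigl|\sum_j\Tr\bigl(\xi^*\pi(a_j)\xi x_j\bigr)\Bigr|
\Bigm|\xi\in M_{N,r}(\C),\ \|\xi\|\le K,\ \|\xi\|_\HS^2\le r\Bigr\}.
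\]
This is a random seminorm in $x$, bounded by
$\|\sum_j\pi(a_j)\otimes x_j^t\|$. Suppose that $\|x\|_S\le1$.
By~(\ref{eq-norm}), the median of $Q_r(x)$ is at most $1+\theta$ once $N'$ is
large, uniformly in $r$ and $x$. Since $\|\xi x_j\xi^*\|_\HS\le K\sqrt r$, the
variable $Q_r(x)$ is an $(L/\sqrt r)$--Lipschitz function of the $X_\iota$, where
$L$ depends only on $S$ and $K$. Hence
\[
\mathbb P\bigl(Q_r(x)>1+2\theta\bigr)\le\exp(-Nr\theta^2/2L^2).
\]

The unit ball of $(M_r(\C)^{l+1},\|\cdot\|_S)$ has a $\theta$--net with at most
$(1+2/\theta)^{2(l+1)r^2}$ points. The supremum of a seminorm over the ball is
at most $(1-\theta)^{-1}$ times its maximum over the net. Choose
$0<\delta<1/2$ with
\[
4(l+1)\,\delta\log(1+2/\theta)\le\theta^2/4L^2.
\]
Note that $\delta$ does not depend on $k$. For large $N'$, outside an event of
probability at most $\sum_{r\ge1}\exp(-Nr\theta^2/4L^2)$, we then have
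\begin{equation}\label{eq-all}
Q_r(x)\le\frac{1+2\theta}{1-\theta}\,\|x\|_S
\quad\text{for all }r\le2\delta N\text{ and all tuples }x\text{ in }M_r(\C).
\end{equation}
This probability tends to $0$ as $N'\to\infty$.

\emph{Passage to $M$.}
Enumerate the reduced words whose letters lie in fixed countable dense subsets
of the spaces $\ker\tau_\iota$. For each $k$, choose $N=N_k$ and a realization
$\pi_k$ of $\pi$ for which (\ref{eq-all}) holds and for which
$|\tr_{N_k}(\pi_k(a))|<1/k$ for the first $k$ of these words $a$. Let
$\mathcal M$ be the tracial ultraproduct of the algebras $M_{N_k}(\C)$. The map
$(\pi_k)_k\colon\Afr\to\mathcal M$ restricts to a $*$--homomorphism on each
$A_\iota$, so by~(\ref{eq-pi}) it is a $*$--homomorphism. It preserves the trace,
and therefore extends to a trace preserving embedding $M\subseteq\mathcal M$.

Let $p\ne0$, $x$ and $\xi$ be as in the statement. Lift $p$ to projections $p_k$
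of rank $r_k$. Then $r_k/N_k\to\tau(p)$, so $1\le r_k\le2\delta N_k$ for almost
all $k$. Lift $\xi$ to matrices $\xi_k=\xi_kp_k$ of norm at most $K$. After
multiplying them by scalars in $[0,1]$ that tend to $1$, we have
$\|\xi_k\|_\HS^2\le r_k$.

The algebra $p\mathcal Mp$ is the quotient of $\prod_kM_{r_k}(\C)$ by an ideal.
Let $(w_\lambda)$ be an approximate unit for this ideal, and let $\tilde x$ be
any lift of $x$. Because $A$ is exact,
$\|\tilde x(1-w_\lambda)\|_S\to\|x\|_S$. So $x$ has a lift $(x^{(k)})_k$ with
$\|x^{(k)}\|_S\le1+\theta$ for all $k$. Now (\ref{eq-all}) gives
\[
\frac1{N_k}\Bigl|\sum_j\Tr\bigl(\xi_k^*\pi_k(a_j)\xi_kx_j^{(k)}\bigr)\Bigr|
\le(1+\ep)\frac{r_k}{N_k}
\]
for almost all $k$, and the lemma follows on taking the limit.
\eproof

\begin{lemma}\label{lem-small}
Let $S=(a_0,\dots,a_l)$ be an orthonormal system and let $\ep>0$. There is
$\delta>0$ such that
\[
\Bigl|\sum_j\langle a_j\xi x_j,\xi\rangle\Bigr|\le(1+\ep)\,\|x\|_S\,\|\xi\|_2^2
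\]
for every tuple $x$ in $M$ and every $\xi\in L^2(M,\tau)$ whose support has
trace at most $\delta$.
\end{lemma}

\bproof
Write $c=c_S$ and choose an integer $R\ge2$ with $6cR^{-1/2}\le\ep/2$. Take
$\delta<1$ from Lemma~\ref{lem-flat} for $K=2^{R/2}$ and $\ep/2$. We may assume
that $\|x\|_S\le1$, that $\|\xi\|_2=1$ and, by approximation, that $\xi\in M$.
Put $T(\zeta,\zeta')=\sum_j\langle a_j\zeta x_j,\zeta'\rangle$. Then
\begin{equation}\label{eq-T}
|T(\zeta,\zeta')|\le c\,\min\bigl\{\|\zeta\|_2\|\zeta'\|_2,\
\|\zeta\|\,\|\zeta'\|_1,\ \|\zeta\|_1\|\zeta'\|\bigr\}.
\end{equation}

A maximal abelian subalgebra of $M$ containing $|\xi|$ is diffuse. In it we can
choose mutually orthogonal projections $q_0,q_1,\dots$ with
$\tau(q_i)=2^{-i-1}\delta$ and $\xi=\sum_i\xi q_i$, such that the values of
$|\xi|$ on $q_i$ do not exceed its values on $q_{i+1}$. Thus
\begin{equation}\label{eq-mono}
\|\xi q_i\|^2\le\|\xi q_{i'}\|_2^2/\tau(q_{i'})\qquad(i<i').
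\end{equation}
There is $i_0\in\{0,\dots,R-1\}$ such that, with $i_n=i_0+nR$ and
$g_n=\|\xi q_{i_n}\|_2$, we have $\sum_{n\ge0}g_n^2\le1/R$. For $n\ge0$ let
$p_n$ be the sum of the $q_i$ with $i_{n-1}<i<i_n$, and put
\[
\xi_n=\xi p_n,\qquad\kappa_n=\bigl(\|\xi_n\|_2^2+g_n^2\bigr)^{1/2}.
\]
Then $\sum_n\kappa_n^2=1$. Since $\tau(p_m)\le2^{-i_{m-1}-1}\delta$,
(\ref{eq-mono}) gives
\begin{equation}\label{eq-blocks}
\tau(p_m)\,\|\xi_n\|^2\le2^{R(n+1-m)}g_n^2\qquad(m,n\ge0).
\end{equation}

Suppose that $\xi_n\ne0$. By~(\ref{eq-blocks}) with $m=n$, the element
$\tau(p_n)^{1/2}\xi_n/\kappa_n$ has norm at most $K$. So Lemma~\ref{lem-flat}
applies to it, with the projection $p_n$ and the tuple $(p_nx_jp_n)_j$. Hence
$|T(\xi_n,\xi_n)|\le(1+\ep/2)\kappa_n^2$, and these diagonal terms add up to at
most $1+\ep/2$.

For $m>n$ we have $\|\xi_m\|_1\le\tau(p_m)^{1/2}\kappa_m$. So
by~(\ref{eq-T}) and~(\ref{eq-blocks}),
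\[
|T(\xi_n,\xi_m)|+|T(\xi_m,\xi_n)|\le2c\,2^{-R(m-n-1)/2}\,g_n\kappa_m.
\]
By the Cauchy--Schwarz inequality, the sum of these terms over all $m>n$ is at
most $2cR^{-1/2}\sum_{k\ge0}2^{-Rk/2}\le4cR^{-1/2}$.

Finally, $\|\xi-\sum_n\xi_n\|_2\le R^{-1/2}$, so replacing $\xi$ by
$\sum_n\xi_n$ changes $T(\xi,\xi)$ by at most $2cR^{-1/2}$. Altogether,
$|T(\xi,\xi)|\le1+\ep/2+6cR^{-1/2}\le1+\ep$.
\eproof

This completes the proof of Theorem~\ref{thm-main}. We end with the case of
group C$^*$--algebras.

\begin{corollary}\label{cor-groups}
Let $G$ be the free product of a countable family of at least two nontrivial
countable amenable groups, and suppose that $G$ is not $(\Z/2\Z)*(\Z/2\Z)$. Then
$F(\Cred(G))$ is the unitization of a nonzero, purely infinite, stably
projectionless \Cs{}, and its ideals are totally ordered.
\end{corollary}

\bproof
The algebra $\Cred(G)$ is the reduced free product of the nuclear
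C$^*$--algebras of the factors, with respect to their canonical traces. We can
group the factors so that $G=G_1*G_2$ with $|G_1|\ge2$ and $|G_2|\ge3$. One
nontrivial element of $G_1$ and two distinct nontrivial elements of $G_2$ then
give Avitzour's condition, and Theorem~\ref{thm-main} applies.
\eproof

\begin{example}
Let $G$ be a free group $\mathbb F_n$ with $2\le n\le\infty$, or let
$G=\mathop{*}_{n\ge2}(\Z/n\Z)$. Then $F(\Cred(G))$ is prime, it has no
nontrivial projections, and its only simple quotient is $\C$.
\end{example}

\bproof
This follows from Corollary~\ref{cor-groups}, since a \Cs{} whose ideals are
totally ordered is prime and has at most one maximal ideal.
\eproof

The second of these groups is the example of \cite{DR2}, whose reduced
C$^*$--algebra has real rank zero, whereas $\Cred(\mathbb F_n)$ is
projectionless. The description above is the same in the two cases.

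\end{document}
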